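\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
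\renewcommand{\phi}{\varphi}

\title[The cost of crossing the algorithmic threshold]{Random restarts on spherical $p$-spin glasses and the cost of crossing the algorithmic threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The spherical $p$-spin glass is a random polynomial on the sphere in dimension $N$. Efficient algorithms reach a threshold energy $N\cdot\ALG$, and large classes of algorithms are known to stop there. This paper determines how the energy grows beyond the threshold when a running time $e^L$ is allowed. For every model without two-spin interaction, which includes the pure models with $p\ge3$, and for $N^{11/12}\ll L\le\gamma_0N$, the best of $e^L$ random restarts of an explicit gradient method has energy $N\cE(L/N)+o(L)$. The function $\cE$ is given by a constrained Parisi-type formula. This value is \emph{optimal} among all procedures that select, by an arbitrary rule, one of the outputs of $e^L$ algorithms making $o(L/\log N)$ adaptive gradient queries each. In the pure model with $L\ll N$, the gain over the threshold is asymptotic to $2\sqrt{p(p-1)}\,L/(p-2)$. This is the $p$-spin counterpart of the super-critical regime found by Legrand and Maillard for beam search on the continuous random energy model. Moreover, for every mixed model and every energy above the threshold, we compute the optimal exponential rate for the success probability of one algorithm making $o(N)$ gradient queries.
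\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

\subsection{Spherical spin glasses and the algorithmic threshold}
The \emph{spherical mixed $p$-spin glass} is defined as follows. Fix an integer $D\ge2$ and numbers $\beta_2,\dots,\beta_D\ge0$, not all zero, and put $\xi(q):=\sum_{p=2}^D\beta_p^2q^p$. Let $G_p\in(\R^N)^{\otimes p}$ be independent tensors with i.i.d.\ standard Gaussian entries. The Hamiltonian is
\[
H(x):=\sqrt N\sum_{p=2}^D\beta_p\la G_p,x^{\otimes p}\ra,\qquad\text{so that}\quad \bbE[H(x)H(y)]=N\xi(\la x,y\ra).
\]
One wishes to find a point of the unit sphere where the \emph{energy} $H$ is large. The model is \emph{pure} if $\xi(q)=q^p$. The \emph{algorithmic threshold} is
\[
\ALG:=\int_0^1\sqrt{\xi''(q)}\,\dd q .
\]
The energy $(\ALG-\eps)N$ can be reached in polynomial time \cite{Sub,AMS}, whereas Lipschitz algorithms do not reach $(\ALG+\eps)N$ \cite{HS1,HS2}. In the pure models with $p\ge3$, the maximum of $H/N$ is strictly larger than $\ALG$.

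These results locate the threshold. They do not say what it costs to go a given distance beyond it. This question was raised for the continuous random energy model (CREM) by Addario-Berry and Maillard \cite{ABM}. Legrand and Maillard \cite{LM} answered it for beam search on the CREM, and proposed the same study for mixed $p$-spin models as an open problem. It is the subject of this paper.

\subsection{Searches and orthogonal gradient ascent}

\begin{definition}
A \emph{$K$-query algorithm} draws a random seed independent of $H$ and then chooses points $y_1,\dots,y_K\in\R^N$ one after the other. After choosing $y_i$ it receives $H(y_i)$ and $\nabla H(y_i)$. It finally outputs a point of the unit ball. Each choice is an arbitrary measurable function of the seed and the previous answers.

A \emph{$(K,L)$-search} is a family of at most $e^L$ such algorithms, together with a rule that selects one of their outputs. The rule may depend on the whole of $H$.
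\end{definition}

Thus a $(K,L)$-search is a first-order method with unlimited computing power, helped by $L/\log2$ bits of arbitrary advice about $H$. The simplest example runs one algorithm $e^L$ times and keeps the best output.

The algorithm that we restart is the following. Fix deterministic \emph{radii} $0=q_0<q_1<\dots<q_n=1$, and put $a_k:=\sqrt{q_k-q_{k-1}}$. Write $P_S$ for the orthogonal projection on a subspace $S$. Draw $e_1$ uniformly on the unit sphere, and define successively
\begin{equation}\label{eq:algo}
x_k:=\sum_{j\le k}a_je_j,\qquad S_k:=\operatorname{span}(e_1,\dots,e_k),\qquad e_{k+1}:=\frac{P_{S_k^\perp}\nabla H(x_k)}{|P_{S_k^\perp}\nabla H(x_k)|}.
\end{equation}
The output is the unit vector $x_n$. We call this \emph{orthogonal gradient ascent}. One run, with the evaluation of its output, takes $n$ queries and a number of arithmetic operations polynomial in $N$.

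\subsection{Statement of results}

\subsubsection*{Notations}
Limits are taken as $N\to\infty$ with $\xi$ fixed, and $a\ll b$ means $a/b\to0$. For $m>0$, let $\cC_m$ be the set of functions $\phi:(0,1)\to(0,\infty)$ such that $q\mapsto\phi(q)+mq$ is non-increasing. Define, for $\gamma\ge0$,
\begin{equation}\label{eq:defE}
J(\phi):=\frac12\int_0^1\Big(\xi''\phi+\frac1\phi\Big)\dd q,\qquad J_m:=\inf_{\cC_m}J,\qquad \cE(\gamma):=\inf_{m>0}\Big(J_m+\frac\gamma m\Big).
\end{equation}
We will see that $\cE$ is a concave increasing bijection from $[0,\infty)$ onto $[\ALG,\infty)$. Its inverse is $I(E):=\sup_{m>0}m(E-J_m)$. Finally, let
\[
\zeta(q):=\frac{\xi'''(q)}{2\,\xi''(q)^{3/2}},\qquad m_*:=\inf_{0<q\le1}\zeta(q).
\]
If $\xi''(0)=0$, that is $\beta_2=0$, then $\zeta>0$ on $(0,1]$ and $\zeta(q)\to\infty$ as $q\to0$. Hence $m_*>0$ in that case.

\subsubsection*{Main result: asymptotic of the best energy}

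\begin{theorem}\label{thm:main}
Assume $\xi''(0)=0$. There is $\gamma_0>0$, depending only on $D$, for which the following holds. Let $L=L(N)$ and $K=K(N)\le N$ satisfy
\[
N^{11/12}\ll L\le\gamma_0N,\qquad (N/L)^2\ll K,\qquad K\log(eN/K)\ll L .
\]

$(i)$ \emph{(Upper bound)} With probability tending to one, the output $x$ of any $(K,L)$-search satisfies $H(x)\le N\cE(L/N)+o(L)$.

$(ii)$ \emph{(Restarts attain it)} There are radii, with $n\le K$, such that the best output $x$ of $\lfloor e^L\rfloor$ independent runs of orthogonal gradient ascent satisfies, with probability tending to one,
\[
H(x)=N\cE(L/N)+o(L).
\]

$(iii)$ \emph{(Stretched exponential regime)} If moreover $L\ll N$, this optimal energy equals
\begin{equation}\label{eq:stretched}
N\cdot\ALG+\frac{L}{m_*}+o(L).
\end{equation}
\end{theorem}

The choice $K=\lfloor\sqrt N\rfloor$ is always admissible. When $L$ is proportional to $N$, so is every $K$ with $1\ll K\ll N$. Consequently, for $\ALG<E<\cE(\gamma_0)$, the energy $EN$ can be found in time $\exp(NI(E)+o(N))$, and no search with $K\ll N$ has a smaller exponent. Near the threshold this exponent is $I(E)\sim m_*(E-\ALG)$.

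\subsubsection*{Complementary results: a single run, and the pure models}
The next theorem has no restriction on the model or on the energy.

\begin{theorem}\label{thm:single}
Let $\xi$ be arbitrary, let $E>\ALG$ and $1\ll K\ll N$. Then
\[
\lim_{N\to\infty}\frac1N\log\,\sup\,\bbP\big(H(x)\ge EN\big)=-I(E),
\]
where the supremum is over all $K$-query algorithms and $x$ is the output. The limit is unchanged if the supremum is restricted to orthogonal gradient ascents.
\end{theorem}

\begin{corollary}\label{cor:pure}
Let $\xi(q)=q^p$ with $p\ge3$. Then \eqref{eq:stretched} reads
\[
2\sqrt{\frac{p-1}p}\,N+\frac{2\sqrt{p(p-1)}}{p-2}\,L+o(L).
\]
For $p=3$, the graph of $\cE$ is the curve parametrized by $q\in(0,1]$ through
\[
\gamma=\frac{(1-q)(1+7q+4q^2)}{12\,q(1+q)^2}-\frac12\log\frac{1+q}{2q},\qquad \cE(\gamma)=\frac{1+6q+q^2}{(1+q)\sqrt{6q}}.
\]
\end{corollary}

\begin{remark}
Optimality in Theorem~\ref{thm:main} is within the class of $(K,L)$-searches. We make no claim about all algorithms of a given running time. The constant $\gamma_0$ produced by our proof is small, and the restriction $L\le\gamma_0N$ is needed only for $(ii)$. The upper bound holds for every $\xi$ and $L$; see Proposition~\ref{prop:UB}.
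\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:comments} compares our results with earlier work and outlines the proof. In Section~\ref{sec:construction} we compute the law of one run, state two main propositions, and deduce Theorem~\ref{thm:main} from them. Section~\ref{sec:prelim} treats the variational problem \eqref{eq:defE} and selects the radii. Section~\ref{sec:moments} contains first and second moment estimates. The two main propositions are proved in Sections~\ref{sec:LB} and~\ref{sec:UB}, and the complementary results in Section~\ref{sec:compl}.

\section{Motivations and comments}\label{sec:comments}

\subsection{Algorithms on spin glasses}
Subag \cite{Sub} reached $\ALG$ by following top eigenvectors of the Hessian from the origin to the sphere. Montanari \cite{Mon} and El Alaoui, Montanari and Sellke \cite{AMS} introduced incremental message passing, which uses a bounded number of gradients. With equal small steps, \eqref{eq:algo} is essentially the spherical version of their method, with a Gram--Schmidt projection in place of the Onsager correction. For $\xi(q)=q^2$ it generates the Lanczos basis. What is specific to this paper is the choice of radii. They are tuned to maximize the probability of a rare success, and some of the steps are macroscopic.

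Huang and Sellke \cite{HS1,HS2} proved that a Lipschitz algorithm exceeds $\ALG+\eps$ with probability at most $e^{-cN}$, where $c>0$ depends on the Lipschitz constant and is not identified. Sellke \cite{Sel} extended the threshold to polynomials of bounded degree in the pure models, and discusses the belief that exceeding it takes exponential time. Benning and D\"oring \cite{BD} proved a law of large numbers for gradient span algorithms, so that a bounded number of restarts brings no gain. To our knowledge, no earlier work gives the exponent of the cost above $\ALG$, or matching bounds on it.

The functional $J$ is the zero-temperature Crisanti--Sommers functional \cite{CS,JT}. Its infimum over concave non-increasing $\phi$ is the limit of $\max H/N$. Its unconstrained minimizer is $(\xi'')^{-1/2}$, with value $\ALG$ and derivative $-\zeta$. Formula \eqref{eq:defE} uses a third constraint, $\phi'\le-m$, in which $m$ is the parameter conjugate to the logarithm of the running time.

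\subsection{Beam search and the CREM: comparison with previous results}
Consider a CREM of depth $T$ and variance profile $\sigma^2$, in the normalization of branching Brownian motion. By \cite[Theorem~1.1]{LM}, a beam of width $e^L$ with $T^{1/3}\ll L\ll T$ exceeds the threshold by
\[
L\int_0^1(\sigma')^+(u)\,\dd u+o(L).
\]
When $\xi''(0)=0$, the function $1/\zeta$ vanishes at $0$. If it is increasing, as in the pure models, or unimodal, then $1/m_*=\int_0^1((1/\zeta)')^+$. So \eqref{eq:stretched} is the same formula with $1/\zeta$ in the role of $\sigma$.

Our upper bound applies to beam search. Start from $e^{L_0}$ points and run $K$ generations. Suppose that each particle makes one query and has at most $b$ children, whose positions are computed from the queries along their ancestral line and from independent randomness. Whatever the width and the selection rule, this is a $(K,L_0+K\log b)$-search.

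One may also compare with the count of local maxima in the pure model. The complexity function of \cite{ABC} has slope $-2m_*$ at the threshold. At the level of expected counts, the local maxima above $(\ALG+\eps)N$ are therefore a fraction $e^{-(2m_*+o_\eps(1))\eps N}$ of all local maxima. The number of restarts that we need is the square root of the number of uniform samples from them that one would need.

\subsection{Overview of the proof}
Both bounds use Gaussian conditioning in a basis adapted to the algorithm. This technique is classical; see \cite{Bol,BD}, the tridiagonal models of \cite{DE}, and the query lower bounds for matrices of \cite{SAR}. In such a basis the energy is a sum of chi-distributed and Gaussian increments.

For the upper bound we build a potential in which $\phi(q)$ is the price of the gradient that has been created at radius $q$ and not yet used. The constraint $\phi'\le-m$ makes the exponential of $mN$ times this potential a supermartingale, for every query algorithm.

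For the lower bound we choose radii that nearly saturate each inequality in that argument. The steps are small where the constraint is inactive, and macroscopic where it is active. There, the radii follow a recursion similar to the state evolution for a spiked tensor \cite{RM}. Heuristically, a lucky run passes below a high local maximum, which then acts as a planted signal.

The main difficulty is to show that the luck comes from the starting point rather than from the disorder. A run has a growing number of steps and is unstable under perturbations, so we do not use Lipschitz concentration. We compare instead two runs on the same Hamiltonian with two runs on independent Hamiltonians. Let $\omega$ be the Frobenius norm of the matrix of inner products between the two bases. When $\xi''(0)=0$, the log-likelihood ratio is essentially $O(N\omega^3)$, with a constant that \emph{does not depend on the number of steps}. The entropic cost of $\omega$ is of order $N\omega^2$. This controls small $\omega$, and a stopping time controls the rest.

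\subsection{Some perspectives}
\noindent\emph{Technical restrictions.} We do not expect the exponent $11/12$ to be optimal. We do not know whether restarts follow $\cE$ all the way up to the ground state in the pure models. The upper bound is already informative there. For $p=3$, the value $q=0.31$ gives $\gamma\approx0.0101$ and $\cE(\gamma)\approx1.6546$, while $\max H/N\approx1.657$. A search with $K\ll N$ thus needs $L\ge N/100$ to approach the ground state.
\smallskip

\noindent\emph{Two-spin interactions.} The hypothesis $\xi''(0)=0$ cannot simply be dropped from Theorem~\ref{thm:main}$(ii)$. For $\xi(q)=q^2$, the maximum of $H$ is itself $(\ALG+o(1))N$. For general $\xi$, the analogy with \cite{LM} suggests that a beam search with very many generations gains $L\int_0^1((1/\zeta)')^+$. This is open.
\smallskip

\noindent\emph{Ising spins.} We conjecture that Theorem~\ref{thm:single} holds on the hypercube, with $J_m$ replaced by the infimum of the extended Parisi functional of \cite{AMS} over order parameters bounded below by $m$.

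\section{Construction of the process and main propositions}\label{sec:construction}

\subsection{Tensors and Gaussian conditioning}
For a subspace $S\subset\R^N$, let
\[
\cH(S):=\bigoplus_{p=2}^D\Sym^p(S),\qquad \cK(S):=\bigoplus_{p=2}^D\Sym^{p-1}(S),
\]
with the Frobenius inner product. The symmetrized tensors $G:=(\Sym G_p)_p$ form a standard Gaussian vector in $\cH(\R^N)$. We write $\Pi_V$ for orthogonal projections in these tensor spaces. For $x,v\in\R^N$ and $f=(f_p)_p\in\cK(\R^N)$, put
\[
\Phi(x):=(\beta_px^{\otimes p})_p,\qquad \Psi(x):=(\sqrt p\,\beta_px^{\otimes(p-1)})_p,\qquad f\cdot v:=(\sqrt p\,\Sym(f_p\otimes v))_p .
\]
For subspaces, $\cF\cdot S$ denotes the span of the products $f\cdot v$. We have
\begin{equation}\label{eq:features}
H(x)=\sqrt N\la G,\Phi(x)\ra,\qquad \la\nabla H(x),v\ra=\sqrt N\la G,\Psi(x)\cdot v\ra,
\end{equation}
as well as $\la\Phi(x),\Phi(y)\ra=\xi(\la x,y\ra)$ and $\la\Psi(x),\Psi(y)\ra=\xi'(\la x,y\ra)$.

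Split each leg of a tensor according to $\R^N=S\oplus S^\perp$. Tensors with different numbers of legs in $S^\perp$ are orthogonal, which gives the following facts. In the last two, $x\in S$, $e\in S^\perp$ is a unit vector, $q=|x|^2$ and $q'=q+a^2$.
\begin{itemize}
\item[(F1)] If $f,f'\in\cK(S)$ and $v,v'\in S^\perp$, then $\la f\cdot v,f'\cdot v'\ra=\la f,f'\ra\la v,v'\ra$, and $f\cdot v$ is orthogonal to $\cH(S)$.
\item[(F2)] $\Phi(x+ae)-\Phi(x)=a\,\Psi(x)\cdot e+R$, where $R\in\cH(S+\R e)$ is orthogonal to $\cH(S)\oplus\cK(S)\cdot S^\perp$, and $|R|^2$ equals
\[
w(q,q'):=\xi(q')-\xi(q)-a^2\xi'(q)=\int_q^{q'}(q'-r)\xi''(r)\,\dd r .
\]
\item[(F3)] $\Psi(x+ae)-\Psi(x)$ is orthogonal to $\cK(S)$ and has squared norm $\xi'(q')-\xi'(q)$.
\end{itemize}

The next lemma is standard. Suppose that the projections of a Gaussian vector $G$ on mutually orthogonal subspaces $W_1,\dots,W_j$ are revealed in succession. Each $W_i$ is a measurable function of an independent seed and of the earlier projections. We call the seed and the projections the \emph{transcript}, and write $V=W_1\oplus\dots\oplus W_j$.

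\begin{lemma}\label{lem:cond}
$(i)$ If $G$ is standard then, given the transcript, $\Pi_{V^\perp}G$ is standard Gaussian in $V^\perp$.

$(ii)$ Let $\mu$ be another Gaussian law. On the event that the marginal of $\mu$ on $V$ is non-degenerate, the law of the transcript under $\mu$ has a density with respect to its law under the standard Gaussian. This density is the ratio of the two marginal densities on $V$, evaluated at $\Pi_VG$.
\end{lemma}

\begin{proof}
Once the first $i-1$ projections are given, $W_i$ is fixed. By induction, under either law, the conditional law of $G$ given the first $i$ projections is the one computed as if $W_1,\dots,W_i$ were deterministic. This proves $(i)$. Multiplying the conditional densities of the successive projections proves $(ii)$.
\end{proof}

\subsection{The law of one run}
Consider a run \eqref{eq:algo} with $n\le N$ and $x_0=0$. Put
\[
s_k:=\sqrt{\xi'(q_k)-\xi'(q_{k-1})},\qquad w_k:=w(q_{k-1},q_k),\qquad f_k:=\frac{\Psi(x_k)-\Psi(x_{k-1})}{s_k}.
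\]
By (F3) the $f_k$ are orthonormal. Let $h_k$ be the normalization of the vector $R$ given by (F2) for the step from $x_{k-1}$ to $x_k$. Let $Y_k:=\la G,h_k\ra$ for $k\le n$. For $k<n$, define $Z_k\in S_k^\perp$ by $\la Z_k,v\ra=\la G,f_k\cdot v\ra$ for all $v\in S_k^\perp$.

\begin{lemma}\label{lem:run}
The spaces $\R h_1,\ f_1\cdot S_1^\perp,\ \R h_2,\ \dots,\ f_{n-1}\cdot S_{n-1}^\perp,\ \R h_n$ are mutually orthogonal, and each is determined by $e_1$ and the projections of $G$ on the earlier ones. One has $e_{k+1}=Z_k/|Z_k|$, and
\begin{equation}\label{eq:energy}
H(x_n)=\sqrt N\Big(\sum_{k<n}a_{k+1}s_k|Z_k|+\sum_{k\le n}\sqrt{w_k}\,Y_k\Big).
\end{equation}
The variables $Y_k$, the variables $|Z_k|$ and the frame $(e_1,\dots,e_n)$ are all independent. Each $Y_k$ is standard Gaussian, $|Z_k|$ has the chi law with $N-k$ degrees of freedom, and the frame is uniformly distributed.
\end{lemma}

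\begin{proof}
The spaces preceding $\R h_k$ lie in $\cH(S_{k-1})\oplus\cK(S_{k-1})\cdot S_{k-1}^\perp$, so they are orthogonal to $h_k$ by (F2). The spaces preceding $f_k\cdot S_k^\perp$ lie in $\cH(S_k)\oplus\operatorname{span}(f_1,\dots,f_{k-1})\cdot S_k^\perp$, so they are orthogonal to it by (F1).

Assume inductively that $Z_j\in S_{j+1}$ for $j<k$. Since $\Psi(x_k)=\sum_{j\le k}s_jf_j$, \eqref{eq:features} gives
\[
P_{S_k^\perp}\nabla H(x_k)=\sqrt N\,P_{S_k^\perp}\sum_{j\le k}s_jZ_j=\sqrt N\,s_kZ_k .
\]
Hence $e_{k+1}=Z_k/|Z_k|$, and \eqref{eq:energy} follows by summing (F2). By Lemma~\ref{lem:cond}$(i)$, given the past, $Y_k$ is standard Gaussian and $Z_k$ is standard Gaussian in $S_k^\perp$. The norm and the direction of $Z_k$ are then independent, which gives the last claim.
\end{proof}

\subsection{Main propositions and proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:LB}
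Assume $\xi''(0)=0$. There are $\gamma_0>0$, depending only on $D$, and $C=C(\xi)$ with the following property. Let $1\ll K\ll N^{1/6}$ and $\gamma=\gamma(N)\in(0,\gamma_0]$. Then there are radii with $n\le K$ such that, with probability tending to one, among any number at least $\exp(\gamma N+CN/K)$ of independent runs, one has energy at least $N\cE(\gamma)-CN/\sqrt K$.
\end{proposition}

\begin{proposition}\label{prop:UB}
For every $\xi$ there is $C=C(\xi)$ with the following property. If $n:=2K+1\le N$ and $t>0$, the output $x$ of any $K$-query algorithm satisfies
\[
\bbP\Big(H(x)>N\cE\Big(\frac{t+n\log(3N/n)}N\Big)+Cn\big(1+\sqrt{t/N}\big)\Big)\le2e^{-t}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} subject to Propositions~\ref{prop:LB} and~\ref{prop:UB}]
By Lemma~\ref{lem:var} below, $\cE$ is concave and increasing, $\cE(0)=\ALG$, and its right derivative at $0$ is $1/m_*$. This gives $(iii)$, and shows that $\cE$ is $(1/m_*)$-Lipschitz.

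Apply Proposition~\ref{prop:UB} with $t=L+\log N$ to each algorithm of the search, and take a union bound. Outside an event of probability $2/N$, all outputs have energy at most $N\cE(L/N)+O(\log N+K\log(eN/K))$. This proves $(i)$.

Let $K':=\min(K,\lfloor N^{13/12}/L\rfloor)$, so that $(N/L)^2\ll K'\ll N^{1/6}$ and $K'\to\infty$. Apply Proposition~\ref{prop:LB} with $K'$ and with $\gamma:=L/N-(C+1)/K'$, which is positive for large $N$. The best of $\lfloor e^L\rfloor$ runs has energy at least $N\cE(L/N)-O(N/\sqrt{K'})$, and $N/\sqrt{K'}\ll L$. Together with $(i)$, this proves $(ii)$.
\end{proof}

\section{Preliminaries on the variational problem}\label{sec:prelim}

\subsection{The minimizer}
The elements of $\cC_m$ are the functions $\phi=u+m(1-q)$ with $u\ge0$ non-increasing. For such a function, put
\[
\Lambda(q):=\int_0^q\phi(r)^{-2}\,\dd r,\qquad g(q):=\xi'(q)-\Lambda(q).
\]

\begin{lemma}\label{lem:var}
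$(i)$ For each $m>0$, $J$ has a minimizer on $\cC_m$. A function $\phi\in\cC_m$ with $J(\phi)<\infty$ is a minimizer if and only if
\begin{equation}\label{eq:KKT}
g\ge0,\qquad g(1)=0,\qquad u\text{ is constant on each open interval where }g>0 .
\end{equation}
A minimizer satisfies $\phi(1-)>0$.

$(ii)$ For a minimizer, let $\gamma_m:=\frac{m^2}2\int_0^1g$. Then
\begin{equation}\label{eq:Egamma}
\cE(\gamma_m)=\int_0^1\Big(\frac1\phi+mg\Big)\dd q .
\end{equation}
The map $m\mapsto\gamma_m$ is continuous and non-decreasing. It tends to $0$ as $m\to0$ and to $\infty$ as $m\to\infty$.

$(iii)$ $\cE$ is a concave increasing bijection from $[0,\infty)$ onto $[\ALG,\infty)$. If $m_*>0$, its right derivative at $0$ is $1/m_*$.
\end{lemma}

\begin{proof}
$(i)$ Along a minimizing sequence, $u(q)\xi'(q)\le\int_0^1\xi''u$ is bounded. Helly's theorem and Fatou's lemma give a minimizer $\phi$. Adding $t\mathbf 1_{(0,q]}$ to $u$ and letting $t\downarrow0$ shows, by monotone convergence, that $g(q)\ge0$ for all $q\le1$. In particular $\Lambda(1)<\infty$, so $u$ does not vanish identically near $1$.

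Suppose that $u(1-)=0$. Choose $\bar q<1$ with $\phi(\bar q)<\xi''(1)^{-1/2}$, and replace $u$ on $(\bar q,1)$ by the constant $u(\bar q)>0$. Since $t\mapsto\xi''t+1/t$ is decreasing for $t<(\xi'')^{-1/2}$, this strictly lowers $J$, a contradiction. Hence $\phi(1-)=u(1-)>0$.

Write $u(q)=\nu([q,1])$ almost everywhere, with $\nu$ a positive measure on $(0,1]$. It has an atom at $1$. Differentiating $J$ along $(1+t)u$ at $t=0$ and using Fubini's theorem,
\begin{equation}\label{eq:slack}
0=\int_0^1g'u\,\dd q=\int g\,\dd\nu .
\end{equation}
So $g$ vanishes on the support of $\nu$, which is \eqref{eq:KKT}. Conversely, \eqref{eq:KKT} implies \eqref{eq:slack}. For any $\tilde\phi\in\cC_m$ with finite $J$, convexity then gives
\[
J(\tilde\phi)-J(\phi)\ge\frac12\int_0^1g'(\tilde u-u)\,\dd q=\frac12\int g\,\dd\tilde\nu\ge0 .
\]

$(ii)$ The quantity $J(u+m(1-q))$ is jointly convex in $(u,m)$, so $J_m$ is convex in $m$. If $u$ corresponds to a minimizer at $m$, the differentiable function $m'\mapsto J(u+m'(1-q))$ touches $m'\mapsto J_{m'}$ from above at $m$. Hence $J_m$ is continuously differentiable, with
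\[
\partial_mJ_m=\frac12\int_0^1(1-q)g'\,\dd q=\frac12\int_0^1g\,\dd q .
\]
Thus $\gamma_m=m^2\partial_mJ_m$ is continuous and non-decreasing. We have $\gamma_m\le m^2\xi(1)/2$ because $g\le\xi'$. We have $\gamma_m\to\infty$ because $J_m\ge m\xi(1)/2$, so that $\partial_mJ_m$ is eventually bounded below by a positive constant.

The convex function $m'\mapsto J_{m'}+\gamma_m/m'$ is stationary at $m$, so $\cE(\gamma_m)=J_m+\gamma_m/m$. By \eqref{eq:slack},
\[
J_m-\int_0^1\frac{\dd q}\phi=\frac12\int_0^1g'\phi\,\dd q=\frac m2\int_0^1g\,\dd q,
\]
and \eqref{eq:Egamma} follows.

$(iii)$ The arithmetic--geometric mean inequality gives $J_m\ge\ALG$. Equality holds exactly when $(\xi'')^{-1/2}\in\cC_m$, that is, when $m\le m_*$. Taking $u=(\xi'')^{-1/2}$ gives $J_m\le\ALG+m\xi(1)/2$. So $\cE(0)=\ALG$. As an infimum of increasing affine functions, $\cE$ is concave, non-decreasing and upper semicontinuous, hence continuous. It is unbounded, since $J_m\ge m\xi(1)/2$ gives $\cE(\gamma)\ge\sqrt{2\gamma\xi(1)}$. It is therefore strictly increasing.

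If $m_*>0$, then $\cE(\gamma)\le\ALG+\gamma/m_*$. For $m>m_*$ we have $J_m>\ALG$, hence $\gamma_m>0$, and $\cE(\gamma_m)\ge\ALG+\gamma_m/m$. By concavity, the right derivative at $0$ lies between $1/m$ and $1/m_*$. Let $m\downarrow m_*$.
\end{proof}

\subsection{Choice of the radii}
Fix $m>0$, a minimizer $\phi$, and $\eps>0$. By \eqref{eq:KKT}, $\Lambda$ is an increasing bijection from $[0,1]$ onto $[0,\xi'(1)]$. Starting from $q_0=0$, define
\begin{equation}\label{eq:radii}
\Lambda(q_{k+1}):=\min\big(\xi'(q_k)+\eps,\ \xi'(1)\big),
\end{equation}
and stop at the first $n$ with $q_n=1$. Since $\xi'\ge\Lambda$, the radii increase and $n\le\lceil\xi'(1)/\eps\rceil$. Let
\[
c(\chi):=\frac{\chi^2-1}2-\log\chi\ \ge\ \frac{(\chi-1)^2}2,\qquad\chi>0 .
\]

\begin{lemma}\label{lem:radii}
There are numbers $\chi_1,\dots,\chi_{n-1}\ge1$ such that
\begin{align}
\sum_{k<n}a_{k+1}s_k\chi_k+m\sum_{k\le n}w_k&\ \ge\ \cE(\gamma_m)-\sqrt\eps-Dm\eps,\label{eq:gain}\\
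\sum_{k<n}c(\chi_k)+\frac{m^2}2\sum_{k\le n}w_k&\ \le\ \gamma_m+\frac{m^2\eps}2.\label{eq:cost}
\end{align}
\end{lemma}

\begin{proof}
Consider one step $[q,q']=[q_k,q_{k+1}]$, with $0\le k<n$. Abbreviate $a=a_{k+1}$ and $w=w_{k+1}$. All integrals below are over $[q,q']$. Put $b:=\int(\Lambda(q')-\Lambda(r))\,\dd r\ge0$. We have $w=\int(\xi'(r)-\xi'(q))\,\dd r$, and $0\le\Lambda(q')-\xi'(q)\le\eps$ by \eqref{eq:radii}. Therefore
\begin{equation}\label{eq:wb}
\int g\ \le\ w+b\ \le\ \int(g+\eps).
\end{equation}
For $k\ge1$, \eqref{eq:radii} also gives $s_k^2\ge\Lambda(q')-\Lambda(q)$. We distinguish three cases.

\emph{Case 1: $k=0$.} Here $w=\int\xi'\ge\int g$. By the Cauchy--Schwarz inequality, $\int1/\phi\le\sqrt{\Lambda(q_1)}\le\sqrt\eps$. Thus $mw\ge\int(1/\phi+mg)-\sqrt\eps$.

\emph{Case 2: $k\ge1$ and $g>0$ on $(q,q')$.} On this interval $\phi$ is affine with slope $-m$. Let $\phi_0>\phi_1>0$ be its limits at the two ends, and take $\chi_k:=\sqrt{\phi_0/\phi_1}$. Direct integration gives
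\[
\Lambda(q')-\Lambda(q)=\frac{a^2}{\phi_0\phi_1},\qquad mb=\frac{a^2}{\phi_1}-\int\frac1\phi=\frac{\chi_k^2-1-2\log\chi_k}m .
\]
Hence $c(\chi_k)=m^2b/2$, and $as_k\chi_k\ge a^2/\phi_1=\int1/\phi+mb$. By \eqref{eq:wb},
\[
as_k\chi_k+mw\ge\int\Big(\frac1\phi+mg\Big).
\]

\emph{Case 3: $k\ge1$ and $g(r_0)=0$ for some $r_0\in(q,q')$.} Take $\chi_k:=1$. By the Cauchy--Schwarz inequality, $as_k\ge\int1/\phi$. Since $\Lambda$ increases, $w\ge\int g-a^2g(q)$. We claim that $g(q)\le D\eps$.

The right derivative of $g$ at $r_0$ is non-negative, so $\phi^{-2}\le\xi''(r_0)$ on $(0,r_0)$. Hence
\[
g(q)\le\xi'(r_0)-\Lambda(q)=\Lambda(r_0)-\Lambda(q)\le(r_0-q)\xi''(r_0).
\]
On the other hand, $\xi'$ is convex, vanishes at $0$, and satisfies $r\xi''(r)\le D\xi'(r)$. Therefore
\[
\frac{(r_0-q)\xi''(r_0)}D\le\frac{r_0-q}{r_0}\,\xi'(r_0)\le\xi'(r_0)-\xi'(q)=\Lambda(r_0)-\xi'(q)\le\eps .
\]
This proves the claim, and so $as_k+mw\ge\int(1/\phi+mg)-Dm\eps a^2$.

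Summing over the steps and using \eqref{eq:Egamma} gives \eqref{eq:gain}. In all three cases the step contributes at most $m^2(w+b)/2$ to the left side of \eqref{eq:cost}. So \eqref{eq:cost} follows from \eqref{eq:wb}.
\end{proof}

\section{Moment estimates}\label{sec:moments}

\subsection{First moment}
Given $\gamma>0$, choose $m$ with $\gamma_m=\gamma$. Given an integer $K\ge1$, take $\eps:=\xi'(1)/K$ and the radii \eqref{eq:radii}, so that $n\le K$. With $\chi_k$ as in Lemma~\ref{lem:radii}, let $A$ be the event that
\begin{equation}\label{eq:defA}
|Z_k|-\sqrt N\chi_k\in[0,1]\quad(k<n),\qquad Y_k-m\sqrt{Nw_k}\in[0,1]\quad(k\le n).
\end{equation}

\begin{proposition}[First moment]\label{prop:first}
Let $\xi$ be arbitrary and $\Gamma>0$. There is $C=C(\xi,\Gamma)$ such that the following holds for $0<\gamma\le\Gamma$, $K\le N^{1/4}$ and $N$ large. On $A$ one has $H(x_n)\ge N\cE(\gamma)-CN/\sqrt K$, and
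\[
\bbP(A)\ge\exp(-\gamma N-CN/K).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:var}$(ii)$, $m$ is bounded in terms of $\xi$ and $\Gamma$. The bound on the energy follows from \eqref{eq:energy} and \eqref{eq:gain}.

By \eqref{eq:cost}, the numbers $\chi_k$ and $m\sqrt{w_k}$ are bounded. By Stirling's formula, the chi density with $d$ degrees of freedom equals $\exp(-d\,c(t/\sqrt d)+O(1))$ at $t$, uniformly for $t/\sqrt d$ in a compact subset of $(0,\infty)$. Here $d=N-k$ with $k\le N^{1/4}$. So the condition on $|Z_k|$ has probability $\exp(-Nc(\chi_k)+O(\sqrt N))$. The condition on $Y_k$ has probability $\exp(-Nm^2w_k/2+O(\sqrt N))$. These conditions are independent by Lemma~\ref{lem:run}. We conclude by \eqref{eq:cost} and the inequality $n\sqrt N\le N/K$.
\end{proof}

\subsection{Second moment}
In this subsection we assume $\xi''(0)=0$, so that only the degrees $p\ge3$ occur in $\Phi$ and $\Psi$. We also assume that the left side of \eqref{eq:cost} is at most $1/8$. Then, for $n\le N/4$ and $N\ge4$, the event $A$ implies
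\begin{equation}\label{eq:bounded}
\max_k|Z_k|\le2\sqrt N,\qquad\sum_kY_k^2\le N .
\end{equation}
Consider two runs on the same Hamiltonian, with the same radii and independent starting points. Objects attached to the second run carry a prime.

\begin{proposition}[Second moment]\label{prop:second}
There is $\delta\in(0,1)$, depending only on $D$, such that if $n\ll N^{1/6}$, then
\[
\bbP(A\cap A')\le(1+o(1))\,\bbP(A)^2+e^{-\delta^2N/17}
\]
for $N$ large, uniformly in the remaining parameters.
\end{proposition}

We start with an inequality on tensors. For $T\in(\R^N)^{\otimes p}$, let $\|T\|_\flat$ be the operator norm of the map $\R^N\to(\R^N)^{\otimes(p-1)}$ obtained by contracting the last leg. We write $\|\cdot\|_F$ for the Frobenius norm.

\begin{lemma}\label{lem:tensor}
For $T,T'\in(\R^N)^{\otimes p}$, matrices $M_1,\dots,M_p$, and any permutation $\pi$ of the legs,
\[
|\la T,(M_1\otimes\dots\otimes M_p)\pi T'\ra|\le\|T\|_\flat\|T'\|_\flat\prod_{i=1}^p\|M_i\|_F .
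\]
\end{lemma}

\begin{proof}
Suppose that $\pi$ fixes the last leg. View $T$ and $\pi T'$ as $N^{p-1}\times N$ matrices, and let $M=M_1\otimes\dots\otimes M_{p-1}$. The left side is
\[
|\tr(T^{\top}M(\pi T')M_p^{\top})|\le\|T\|_\flat\|M\|_F\|T'\|_\flat\|M_p\|_F .
\]
Suppose now that $\pi$ moves the last leg to position $j<p$. Applying $M_p^\top$ to the last leg of $T$ gives a tensor of Frobenius norm at most $\|T\|_\flat\|M_p\|_F$. Applying $M_j$ to the $j$-th leg of $\pi T'$ gives one of Frobenius norm at most $\|T'\|_\flat\|M_j\|_F$. Each remaining $M_i$ has operator norm at most $\|M_i\|_F$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

Let $S:=S_n$. For $0\le j\le n$, put
\[
\omega_j^2:=\|P_SP_{S_j'}\|_F^2=\sum_{i\le j}|P_Se_i'|^2,
\]
and set $S'_{n+1}:=S'_n$ and $\omega_{n+1}:=\omega_n$. For $1\le j\le n+1$, the \emph{$j$-th partial transcript} of the second run consists of $e_1'$ and of the variables $Y_k'$, $Z_k'$ with $k<j$. It determines $S'_j$. For $j=n+1$ it is the full transcript. Let $A_j'\supset A'$ be the event that these variables satisfy \eqref{eq:defA}. We write $\bbP^\otimes$ for the law of two runs on independent Hamiltonians.

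\begin{lemma}\label{lem:LR}
There is $C_D\ge1$, depending only on $D$, with the following property. On the event $A\cap A_j'\cap\{\omega_{j-1}\le\frac1{2(D+1)^2}\}$, the joint law under $\bbP$ of the first transcript and the $j$-th partial transcript has a density $\cL_j$ with respect to its law under $\bbP^\otimes$. It satisfies
\[
\log\cL_j\le C_D\big(N\omega_{j-1}^2\omega_j+n^2\omega_{j-1}^2\big).
\]
\end{lemma}

\begin{proof}
Let $V$ be the sum of the spaces of Lemma~\ref{lem:run} for the first run. Let $V'$ be the sum of those revealed in the $j$-th partial transcript. The observed projections of $G$ on these spaces are
\[
\Theta=\sum_{k\le n}Y_kh_k+\sum_{k<n}|Z_k|\,f_k\cdot e_{k+1},\qquad
\Theta'=\sum_{k<j}Y'_kh'_k+\sum_{k<\min(j,n)}|Z'_k|\,f'_k\cdot e'_{k+1}.
\]
Write $\omega:=\omega_{j-1}$, and let $\lambda_i$ be the singular values of $\Pi_V\Pi_{V'}$.

\emph{Step 1: the angles between $V$ and $V'$.} On $(\R^N)^{\otimes p}$, let $Q_0:=P_S^{\otimes p}$. For $1\le i\le p$, let $Q_i$ be the same product with the $i$-th factor replaced by $P_{S^\perp}$. These projections have orthogonal ranges. The degree $p$ component of every element of $V$ lies in the range of $\sum_iQ_i$. The same holds for $V'$ and the projections $Q_l'$ built from $S'_{j-1}$.

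Each product $Q_iQ_l'$ has at least $p-2\ge1$ factors equal to $P_SP_{S'_{j-1}}$, so its operator norm is at most $\omega$. Its trace is a product of traces, and is bounded by one of
\[
\omega^{2p},\qquad n\,\omega^{2(p-1)},\qquad N\omega^{2(p-1)},\qquad n^2\omega^{2(p-2)} .
\]
Since $p\ge3$ and $\omega\le1$, we obtain
\begin{equation}\label{eq:angles}
\max_i\lambda_i\le(D+1)^2\omega\le\tfrac12,\qquad \sum_i\lambda_i^2=\tr(\Pi_V\Pi_{V'})\le D(D+1)^2(N\omega^4+n^2\omega^2).
\end{equation}

\emph{Step 2: the likelihood ratio.} Given the first transcript, $G$ is Gaussian with mean $\Theta$ and covariance $\mathrm{Id}-\Pi_V$. By \eqref{eq:angles}, its marginal on $V'$ is non-degenerate, so Lemma~\ref{lem:cond}$(ii)$ applies to the second run. Let $\theta_i$ and $\theta_i'$ be the coordinates of $\Theta$ and $\Theta'$ along the pairs of singular vectors. Under this conditional law, with $V'$ regarded as fixed, the $\theta_i'$ are independent Gaussian variables of mean $\lambda_i\theta_i$ and variance $1-\lambda_i^2$. Directions of $V'$ orthogonal to $V$ do not contribute to the ratio. Hence
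\begin{align*}
\log\cL_j&=\sum_i\Big(-\frac12\log(1-\lambda_i^2)+\frac{\theta_i'^2}2-\frac{(\theta_i'-\lambda_i\theta_i)^2}{2(1-\lambda_i^2)}\Big)\\
&\le\sum_i\big(\lambda_i^2+\lambda_i\theta_i\theta_i'\big)=\sum_i\lambda_i^2+\la\Theta,\Theta'\ra .
\end{align*}

\emph{Step 3: the inner product.} The degree $p$ component of $\Theta$ is $\sqrt p\,\Sym T$, where
\[
T:=p^{-1/2}\sum_kY_k(h_k)_p+\sum_k|Z_k|\,(f_k)_p\otimes e_{k+1}\ \in\ S^{\otimes p}.
\]
Each of the families $(h_k)$, $(f_k)$ and $(e_k)$ is orthonormal. By \eqref{eq:bounded}, the first sum has Frobenius norm at most $\sqrt N$, and the second has $\|\cdot\|_\flat$-norm at most $2\sqrt N$. Thus $\|T\|_\flat\le3\sqrt N$. In the same way, the degree $p$ component of $\Theta'$ is $\sqrt p\,\Sym T'$, with
\[
\|T'\|_\flat\le3\sqrt N,\qquad T'\in(S'_{j-1})^{\otimes(p-1)}\otimes S_j' .
\]
The inner product of these two components is $p$ times the average of $\la T,\pi T'\ra$ over permutations $\pi$. In $\la T,\pi T'\ra$ we may insert $P_SP_{S_j'}$ on one leg and $P_SP_{S'_{j-1}}$ on the others. Lemma~\ref{lem:tensor} then bounds it by $9N\omega^{p-1}\omega_j$. Summing over $3\le p\le D$,
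\[
|\la\Theta,\Theta'\ra|\le9D^2N\omega^2\omega_j .
\]
Together with \eqref{eq:angles} and $\omega^4\le\omega^2\omega_j$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:second}]
We first estimate $\omega_n$ under $\bbP^\otimes$. Given the first run and $e_1',\dots,e_{i-1}'$, the vector $e_i'$ is uniform on the unit sphere of a space of dimension $d\ge N/2$. So $|P_Se_i'|^2$ is at most the squared norm $B$ of the projection of $e_i'$ on a fixed subspace of dimension $n$.

Let $X_n$ and $X_d$ be chi-squared variables with $n$ and $d$ degrees of freedom, with $X_d$ independent of $B$. Then $BX_d$ has the law of $X_n$. By Jensen's inequality, $\bbE[e^{NB/8}]\le\bbE[e^{NX_n/(8d)}]\le2^{n/2}$. It follows that $\bbE^\otimes[e^{N\omega_n^2/8}]\le2^{n^2/2}$. Hence, for all $j$ and all $t>0$,
\begin{equation}\label{eq:tail}
\bbE^\otimes\big[e^{N\omega_j^2/16}\,\mathbf 1_{\{\omega_j>t\}}\big]\le2^{n^2/2}e^{-Nt^2/16}.
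\end{equation}

Take $\delta:=\min\big(\frac1{2(D+1)^2},\frac1{32C_D}\big)$, and $N$ so large that $n^2\le\delta N$. By Lemma~\ref{lem:LR},
\begin{equation}\label{eq:crude}
\log\cL_j\le N\omega_j^2/16\qquad\text{on }A\cap A_j'\cap\{\omega_{j-1}\le\delta\}.
\end{equation}

If $\omega_n>\delta$, there is a first $j\le n$ with $\omega_j>\delta$. We stop the second run at that point and use \eqref{eq:crude} and \eqref{eq:tail}:
\begin{align*}
\bbP(A\cap A',\ \omega_n>\delta)&\le\sum_{j=1}^n\bbE^\otimes\big[\cL_j\mathbf 1_{A\cap A_j'}\mathbf 1_{\{\omega_{j-1}\le\delta<\omega_j\}}\big]\\
&\le n\,2^{n^2/2}e^{-\delta^2N/16}\le e^{-\delta^2N/17}.
\end{align*}

On $\{\omega_n\le\delta\}$ we use the full transcripts. Since $n\ll N^{1/6}$, we can choose $t=t(N)$ with $n/\sqrt N\ll t\ll N^{-1/3}$. On $A\cap A'\cap\{\omega_n\le t\}$, Lemma~\ref{lem:LR} gives $\log\cL_{n+1}\le C_D(Nt^3+n^2t^2)=o(1)$. On $\{t<\omega_n\le\delta\}$ we use \eqref{eq:crude}. Under $\bbP^\otimes$, the events $A$, $A'$ and the two frames are independent, by Lemma~\ref{lem:run}. Therefore \eqref{eq:tail} yields
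\[
\bbP(A\cap A',\ \omega_n\le\delta)\le\bbP(A)^2\Big(e^{o(1)}+2^{n^2/2}e^{-Nt^2/16}\Big)=(1+o(1))\,\bbP(A)^2 .
\]
Adding the two bounds finishes the proof.
\end{proof}

\section{Lower bound on the best energy}\label{sec:LB}

\begin{proof}[Proof of Proposition~\ref{prop:LB}]
Let $\delta$ be as in Proposition~\ref{prop:second}, and set $\gamma_0:=\delta^2/40$. Take the radii and the event $A$ of Proposition~\ref{prop:first}, and let $C_1$ be the constant of that proposition for $\Gamma=1$. Since $\gamma\le\gamma_0<1/40$ and $K\to\infty$, the left side of \eqref{eq:cost} is at most $1/8$ for large $N$. So Proposition~\ref{prop:second} applies.

Let $\varpi:=\bbP(A\,|\,G)$ be the proportion of starting points for which $A$ occurs. Then $\bbE[\varpi]=\bbP(A)$ and $\bbE[\varpi^2]=\bbP(A\cap A')$. By Proposition~\ref{prop:first},
\[
\bbP(A)^2\ge e^{-\delta^2N/20-o(N)}\gg e^{-\delta^2N/17}.
\]
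Proposition~\ref{prop:second} thus gives $\bbE[\varpi^2]=(1+o(1))\bbE[\varpi]^2$. By Chebyshev's inequality, $\varpi\ge\bbP(A)/2$ with probability tending to one.

Given $G$, the runs are independent. With $M\ge\exp(\gamma N+(C_1+1)N/K)$ runs, the conditional probability that $A$ fails for all of them is at most $e^{-M\varpi}$. On the event $\{\varpi\ge\bbP(A)/2\}$ this is at most $\exp(-e^{N/K}/2)$, which tends to zero. A run for which $A$ holds has energy at least $N\cE(\gamma)-C_1N/\sqrt K$. The proposition follows with $C=C_1+1$.
\end{proof}

\section{Upper bound on the best energy}\label{sec:UB}

In this section $\xi$ is arbitrary. Fix a $K$-query algorithm, and let $n=2K+1\le N$.

\subsection{An exploration that simulates the algorithm}
We construct orthonormal vectors $e_1,\dots,e_n$, with spans $S_k$, and increasing subspaces $\cF_k\subset\cK(S_k)$. We start from $S_0=\{0\}$ and $\cF_0=\{0\}$. After $k$ steps we know the seed and the projection of $G$ on
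\[
V_k:=\cH(S_k)\oplus\cF_k\cdot S_k^\perp .
\]
Let $\cG_k$ be the $\sigma$-field of this information. The construction maintains the property
\begin{equation}\label{eq:invariant}
\la G,f\cdot v\ra=0\qquad\text{for all }f\in\cF_k,\ v\in S_k^\perp .
\end{equation}

To make a step, choose in a $\cG_k$-measurable way an element $f\in\cK(S_k)$ that is orthogonal to $\cF_k$ and is either zero or a unit vector. Put $\cF_{k+1}:=\cF_k+\R f$. Reveal the vector $Z\in S_k^\perp$ defined by $\la Z,v\ra=\la G,f\cdot v\ra$ for $v\in S_k^\perp$. At this point we know the projection of $G$ on
\begin{equation}\label{eq:half}
\cH(S_k)\oplus\cF_{k+1}\cdot S_k^\perp .
\end{equation}
If $f\ne0$, then by (F1) and Lemma~\ref{lem:cond}$(i)$, $Z$ is conditionally standard Gaussian in $S_k^\perp$. In that case we set $e_{k+1}:=Z/|Z|$. If $f=0$, then $Z=0$, and we may choose any $\cG_k$-measurable unit vector $e_{k+1}\in S_k^\perp$. Finally we reveal the projection of $G$ on $V_{k+1}$, which contains \eqref{eq:half}. Property \eqref{eq:invariant} is preserved because $Z\in S_{k+1}$.

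A query at $y$ is simulated by two steps. In the first, take $f=0$ and choose $e_{k+1}$ so that $y\in S_{k+1}$. In the second, let $f$ be the normalized component of $\Psi(y)$ orthogonal to $\cF_{k+1}$, or zero if that component vanishes. Then $\Psi(y)\in\cF_{k+2}$, so $\nabla H(y)\in S_{k+2}$ by \eqref{eq:features} and \eqref{eq:invariant}. Hence $H(y)$ and $\nabla H(y)$ are $\cG_{k+2}$-measurable. A last step, with $f=0$, ensures that the output $x$ belongs to $S_n$.

\subsection{The supermartingale}

\begin{lemma}\label{lem:super}
For every deterministic $\alpha\in\R^n$ with $|\alpha|\le1$ and every $m>0$,
\[
\bbE\Big[\exp\Big(mH\Big(\sum_{k\le n}\alpha_ke_k\Big)\Big)\Big]\le e^{mNJ_m}.
\]
\end{lemma}

\begin{proof}
Let $u+m(1-q)$ be a minimizer of $J$ on $\cC_m$. For $B>0$, let $\phi:=\min(u,B)+m(1-q)$, extended to $[0,1]$ by its one-sided limits. This function is bounded and bounded away from zero, and $\phi(q)+mq$ is non-increasing. Moreover $J(\phi)\to J_m$ as $B\to\infty$. So it is enough to prove the bound with $J(\phi)$ in place of $J_m$.

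Put $X_k:=\sum_{j\le k}\alpha_je_j$ and $t_k:=\sum_{j\le k}\alpha_j^2$. Let $\rho_k:=|\Psi(X_k)-\Pi_{\cF_k}\Psi(X_k)|^2$, which measures the part of the gradient at $X_k$ that has not yet been revealed. Define
\[
U_k:=\frac{H(X_k)}N+\frac{\phi(t_k)\rho_k}2+\frac12\int_{t_k}^1\Big(\xi''\phi+\frac1\phi\Big)\dd r .
\]
Then $U_0=J(\phi)$ and $NU_n\ge H(X_n)$. We show that $e^{mNU_k}$ is a supermartingale.

Fix $k<n$. Write $a=\alpha_{k+1}$, $q=t_k$ and $q'=t_{k+1}$, and let $f$ and $Z$ be as in the corresponding step. Put $s:=\la f,\Psi(X_k)\ra$ and
\[
\rho:=|\Psi(X_k)-\Pi_{\cF_{k+1}}\Psi(X_k)|^2 .
\]
Both are $\cG_k$-measurable. We have $\rho_k=\rho+s^2$, and $\rho_{k+1}=\rho+\xi'(q')-\xi'(q)$ by (F3). By (F2) and \eqref{eq:invariant},
\[
H(X_{k+1})-H(X_k)=\sqrt N\big(as|Z|+\la G,\Delta\ra\big),
\]
where $\Delta:=a\big(\Psi(X_k)-\Pi_{\cF_{k+1}}\Psi(X_k)\big)\cdot e_{k+1}+R$. The vector $\Delta$ is determined by $\cG_k$ and $Z$, and it is orthogonal to the space \eqref{eq:half}. So, given $\cG_k$ and $Z$, the variable $\la G,\Delta\ra$ is centered Gaussian with variance $a^2\rho+w(q,q')$.

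For the other term we use
\[
\sqrt N\,as|Z|\le\frac{N\phi(q)s^2}2+\frac{a^2|Z|^2}{2\phi(q)} .
\]
Since $ma^2\le\phi(q)-\phi(q')<\phi(q)$, and $Z$ is either zero or standard Gaussian in dimension at most $N$,
\[
\bbE\Big[\exp\Big(\frac{ma^2|Z|^2}{2\phi(q)}\Big)\,\Big|\,\cG_k\Big]\le\Big(1-\frac{ma^2}{\phi(q)}\Big)^{-N/2}.
\]
The terms in $s^2$ cancel, and we are left with
\begin{align*}
\frac2N\log\bbE\big[e^{mN(U_{k+1}-U_k)}\,\big|\,\cG_k\big]
\le{}&-\log\Big(1-\frac{ma^2}{\phi(q)}\Big)-m\int_q^{q'}\frac{\dd r}{\phi(r)}\\
&+m\rho\,\big(ma^2+\phi(q')-\phi(q)\big)\\
&+m\int_q^{q'}\xi''(r)\big(m(q'-r)+\phi(q')-\phi(r)\big)\,\dd r .
\end{align*}
The first line is non-positive because $\phi(r)\le\phi(q)-m(r-q)$ for $r\ge q$. The other two are non-positive because $\phi(r)+mr$ is non-increasing.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:UB}}
Let $\mathcal N$ be an $(n/N)$-net of the unit ball of $\R^n$, contained in that ball, with at most $(3N/n)^n$ points. Put $t':=t+n\log(3N/n)$, and choose $m$ with $\gamma_m=t'/N$. Then $NJ_m+t'/m=N\cE(t'/N)$, as shown in the proof of Lemma~\ref{lem:var}$(ii)$. By Lemma~\ref{lem:super}, Markov's inequality and a union bound, with probability at least $1-e^{-t}$,
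\[
\max_{\alpha\in\mathcal N}H\Big(\sum_k\alpha_ke_k\Big)\le N\cE(t'/N).
\]

The Lipschitz constant of $H$ on the unit ball is at most $\sqrt N\sum_pp\beta_p\|G_p\|$, where $\|\cdot\|$ is the injective norm. The standard net argument gives $\bbE\|G_p\|=O(\sqrt N)$, and $\|G_p\|$ is a $1$-Lipschitz function of $G_p$. By Gaussian concentration, the Lipschitz constant of $H$ is at most $C(N+\sqrt{Nt})$ with probability at least $1-e^{-t}$.

The output $x$ lies in the unit ball of $S_n$, so it is within distance $n/N$ of $\sum_k\alpha_ke_k$ for some $\alpha\in\mathcal N$. On the intersection of the two events above, $H(x)\le N\cE(t'/N)+Cn(1+\sqrt{t/N})$. \qed

\section{Proofs of complementary results}\label{sec:compl}

\subsection{The success probability of a single run (Theorem~\ref{thm:single})}
By \eqref{eq:defE}, the inequality $\cE(\gamma)\ge E$ is equivalent to $\gamma\ge I(E)$. So $I$ is the inverse of $\cE$, and $I(E)>0$.

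Let $0<\gamma<I(E)$, and apply Proposition~\ref{prop:UB} with $t=\gamma N$. Since $K\ll N$ and $\cE$ is continuous, the level in that proposition is $N\cE(\gamma)+o(N)$. This is smaller than $EN$ for large $N$. Hence every $K$-query algorithm succeeds with probability at most $2e^{-\gamma N}$.

Let now $\gamma>I(E)$, so that $\cE(\gamma)>E$. Apply Proposition~\ref{prop:first} with $\Gamma=\gamma$ and with a fixed number of steps $K_0$, so large that $\cE(\gamma)-C/\sqrt{K_0}\ge E$. For large $N$ we have $K_0\le K$. The resulting orthogonal gradient ascent succeeds with probability at least $\exp(-\gamma N-CN/K_0)$. Letting $K_0\to\infty$, and then $\gamma\to I(E)$ in both bounds, proves the theorem. \qed

\subsection{The pure models (Corollary~\ref{cor:pure})}
For $\xi(q)=q^p$ one has $\ALG=2\sqrt{(p-1)/p}$ and
\[
\zeta(q)=\frac{p-2}{2\sqrt{p(p-1)}}\,q^{-p/2}.
\]
So $m_*=\zeta(1)$, which gives the first claim.

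Let $p=3$ and $q\in(0,1]$. Put $m:=1/((1+q)\sqrt{6q})$, and
\[
\phi(r):=(6r)^{-1/2}\quad\text{for }r\le q,\qquad\phi(r):=m(1+2q-r)\quad\text{for }r\ge q .
\]
This function is continuous. It belongs to $\cC_m$ because $\zeta(r)\ge1/(2q\sqrt{6q})\ge m$ for $r\le q$. We find $g=0$ on $[0,q]$, and
\[
g(r)=\frac{3(r-q)^2(1-r)}{1+2q-r}\qquad\text{on }[q,1].
\]
Thus \eqref{eq:KKT} holds, and $\phi$ is a minimizer. Integrating $g$ gives the stated value of $\gamma=\gamma_m$. Then \eqref{eq:Egamma} reads
\[
\cE(\gamma)=\frac{2q\sqrt{6q}}3+\frac1m\Big(\log\frac{1+q}{2q}+2\gamma\Big)=\frac{1+6q+q^2}{(1+q)\sqrt{6q}} .
\]
Finally, $\gamma$ is continuous in $q$, vanishes at $q=1$, and tends to infinity as $q\to0$. So the whole graph of $\cE$ is covered. \qed

\end{document}
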